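\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\bigskip\begin{center}\bf #1\end{center}\medskip}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cS}{{\cal S}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
\bf DISSIPATIVE SCHR\"ODINGER OPERATOR\\
WITH A SINGLE INVARIANT SUBSPACE
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.} A smooth potential with nonnegative imaginary part is constructed for which the Schr\"odinger operator on the half-line is m-sectorial and has exactly one nontrivial invariant subspace. Such an operator admits neither a spectral decomposition nor a triangular model. In a suitable weighted space the same differential expression generates an operator with no nontrivial invariant subspace at all.

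\sect{\S\,1. Introduction}

Since the work of Naimark [1], the spectral analysis of the operator $L=-d^2/dx^2+V(x)$ with complex potential has aimed at splitting the space into invariant subspaces on which $L$ acts in a simple way. For short-range potentials much is known. If $L$ is dissipative and completely nonselfadjoint, $V$ is bounded with finite first moment and there are no spectral singularities, then by a theorem of Stepin [2] the operator is similar to the direct sum of the free one and a finite matrix. Spectral singularities and singular components can be treated by means of the functional model (see [3], [4]). For a general locally integrable potential one has the generalized spectral function of Marchenko [5]. This is a functional on a space of entire functions, and by itself it produces no invariant subspaces. The question is whether any kind of decomposition survives in general, at least in the dissipative case.

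The weakest substitute for the spectral theorem is a triangular representation, that is, a maximal chain of subspaces all of which are invariant. Invariant subspaces are known to be plentiful when the resolvent is compact [6], or when its imaginary part belongs to the Macaev ideal (see [7]). The latter covers bounded potentials whose imaginary part has power decay. For abstract operators the invariant subspace problem was recently solved in the negative in [8], after the hyperinvariant subspace problem had been solved in [9]; see [10] and [11] for expositions and further results. The operator of [8] is a limit of matrices designed for the purpose, and no tridiagonal form of it is evident (see [11, \S\,5]). A Schr\"odinger operator leaves much less freedom. The kernel of its resolvent is symmetric, and on each side of the diagonal it is a product of two functions of one variable.

We show that spectral decomposition nevertheless fails completely in this class. Theorem 1 gives a dissipative Schr\"odinger operator with smooth potential whose only invariant subspaces are $\{0\}$, the whole space and one more subspace. Theorem 2 gives an ordinary differential operator of second order with no nontrivial invariant subspace.

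The paper is organized as follows. The results are formulated and discussed in \S\,2. In \S\,3 we describe the operators on finite intervals from which $L$ is built, and two ways of continuing them. In \S\,4 we construct nilpotent Jacobi matrices with a prescribed initial block and uniformly bounded entries (statement 1). They are used in \S\,5 to merge any finite set of eigenvalues into one Jordan block (statement 2). The potential is constructed in \S\,6 (statement 3), and the theorems are proved in \S\,7.

\sect{\S\,2. Statement of main results}

In $\cH={\rm L}_2(0,\infty)$ let $L=-d^2/dx^2+V(x)$ be defined on the maximal domain
$$
D(L)=\{y\in\cH:\ y'\ \mbox{is locally absolutely continuous},\ -y''+Vy\in\cH,\ y(0)=0\}.
$$
Put $[\varphi,\psi]=\int\varphi\psi\,dx$. The sign $\perp$ and the word {\it symmetric} always refer to this bilinear form. Subspaces are closed, and a subspace is nontrivial if it differs from $\{0\}$ and from the whole space. Fix an arbitrary $\varepsilon\in(0,\pi/2)$ and let
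$$
\Sigma_0=\{z\ne0:\ 0<\arg z<\varepsilon\},\qquad \Sigma=1+\Sigma_0 .
$$

{\bf Theorem 1.} {\it There is a potential $V\in{\rm C}^\infty[0,\infty)$ with ${\rm Im}\,V\geqslant0$ such that $L$ has a bounded inverse, its numerical range lies in $\overline\Sigma$, and exactly one nontrivial subspace $M\subset\cH$ is invariant under $L^{-1}$. This subspace satisfies $M^\perp=M$.}

\medskip

The operator $L$ is thus m-sectorial and maximal dissipative. Invariance under $L^{-1}$ is equivalent to invariance under all resolvents $(L-z)^{-1}$, $z\notin\overline\Sigma$, and hence under either of the contraction semigroups $e^{itL}$ and $e^{-tL}$. Since $M$ has infinite dimension and codimension, we get at once

\medskip

{\bf Corollary.} {\it The operator $L$ has no eigenvalues and no triangular representation, and no nontrivial bounded projection commutes with its resolvent. A nonzero solution $e^{itL}\varphi$, $t\geqslant0$, of the Schr\"odinger equation spans $M$ if $\varphi\in M$, and spans $\cH$ otherwise.}

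\medskip

The remaining subspace can be removed by a change of norm.

\medskip

{\bf Theorem 2.} {\it The potential in theorem 1 can be chosen together with a smooth weight $w\geqslant1$ so that $L^{-1}$ acts boundedly in the Hilbert space $\cH_w=\{y:wy\in\cH\}$ and has no nontrivial invariant subspace there.}

\medskip

Multiplication by $w$ turns the part of $L$ in $\cH_w$ into the operator
$$
-\frac{d^2}{dx^2}+\frac{2w'}{w}\,\frac d{dx}+\Big(V+\frac{w''}{w}-\frac{2w'^2}{w^2}\Big)
$$
in $\cH$, with maximal domain and Dirichlet condition. So the Green operator of a Sturm--Liouville problem with smooth coefficients can be a counterexample to the invariant subspace problem.

Our construction gives no bound on $V$. We do not know whether the same can happen for bounded potentials, or whether $M$ can be removed without a weight.

The potential is obtained by alternating two operations. The first appends the mirror image of the potential built so far. The second appends a weakly coupled piece which merges many eigenvalues into one Jordan block. The idea of separating copies of a Jordan block by polynomials and then averaging over the copies (lemma 5) is taken from [8], in the form given in [10, lemma 2.3]. The main new point is that the merging can be done by a local potential, with bounds independent of the number of eigenvalues and with control of the invariant subspaces of the resulting block. For this we add point masses, as in Uvarov [12], to the spectral function of a classical nilpotent matrix.

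\sect{\S\,3. Operators on a finite interval}

{\bf Definition 1.} {\it Let $\ell\geqslant1$, $h\in\Sigma_0$, and let $\rho>0$, $w\geqslant1$ and $W$ be smooth functions on $[0,\ell]$ with $W(x)\in\Sigma$. The} cell {\it with these data is the operator in ${\rm L}_2(0,\ell)$ associated with the form
$$
\mathfrak t[y]=\int_0^\ell\big(\rho^2|(y/\rho)'|^2+W|y|^2\big)\,dx+h\,|\delta(y)|^2,\qquad \delta(y)=y(\ell)/\rho(\ell),
$$
on the functions $y\in{\rm W}_2^1(0,\ell)$ with $y(0)=0$. A cell is} simple {\it if all its eigenvalues are algebraically simple.}

\medskip

In \S\S\,3--5 the letter $L$ denotes a cell. It is a regular Sturm--Liouville operator with potential $\rho''/\rho+W$, and its numerical range lies in $\Sigma$. The weight enters only through the norms $\|y\|_w=\|wy\|$ and $\|A\|_w=\|wAw^{-1}\|$. If $A$ is symmetric, then $\|A^*\|_w=\|A\|_w$; comparing the spectral radius of $A^*A$ with its norm we get $\|A\|\leqslant\|A\|_w$.

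\medskip

{\bf Lemma 1.} {\it {\rm(a)} A cell is simple for all but countably many $h$.

{\rm(b)} For a simple cell the Riesz projections of the first $j$ eigenvalues tend strongly to $I$ as $j\to\infty$, and their norms tend to $1$.

{\rm(c)} For simple eigenvalues $\nu_1,\dots,\nu_N$ there are $W_1,\dots,W_N\in{\rm C}_0^\infty(0,1)$ such that the corresponding eigenvalues for $W+\sum s_kW_k$ depend on $s\in\mathbb C^N$ biholomorphically near $s=0$.}

\medskip

{\bf Proof.} The eigenvalues are the points at which a nonconstant meromorphic function takes the value $h$, and this function has countably many critical values. This gives (a). The eigenfunctions $e_j$, normalized by $[e_j,e_j]=1$, are complete and differ from $\pm\sqrt{2/\ell}\,\sin((j-1/2)\pi x/\ell)$ by $O(1/j)$ (see [13, ch.\,1]), whence (b). Finally, $\partial\nu_i/\partial s_k=\int W_ke_i^2$, so for (c) we need the functions $e_i^2$ to be linearly independent on $(0,1)$. This holds because, for the solution with Cauchy data $(0,1)$ and spectral parameter $\nu$, the Taylor coefficient of its square at $x^{2k+2}$ is a polynomial in $\nu$ of exact degree $k$.

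\medskip

A {\it Jacobi matrix} means a complex symmetric tridiagonal matrix with nonzero off-diagonal entries. We continue a cell in two ways. Its {\it doubling} is the operator in ${\rm L}_2(0,\ell)\oplus{\rm L}_2(0,\ell)$, with the weight $w$ on both summands, defined by the form
$$
\mathfrak t[y_1]+\mathfrak t[y_2]+\beta\,|\delta(y_1-y_2)|^2,\qquad\beta>0 .
$$
The {\it attachment} of a Jacobi matrix $B$ of size $d$ is the operator in ${\rm L}_2(0,\ell)\oplus\mathbb C^d$ defined by
$$
\mathfrak t[y]+\beta\big(\delta(y)\overline{\xi_1}+\xi_1\overline{\delta(y)}\big)+(B\xi,\xi),\qquad\beta\in\mathbb C\setminus\{0\}.
$$
The coordinates of $\mathbb C^d$ may carry any weights $w_k\geqslant1$.

\medskip

{\bf Lemma 2.} {\it There is $c_\varepsilon>0$ with the following property. Let $\cL$ be a doubling of $L$, or an attachment with $|\beta|\leqslant c_\varepsilon\dist(h,\partial\Sigma_0)$ and $\|B-\lambda\|\leqslant c_\varepsilon\dist(\lambda,\partial\Sigma)$ for some $\lambda\in\Sigma$. Then the numerical range of $\cL$ lies in $\Sigma$, and for every $\eta>0$ there is a simple cell $L'$ on a longer interval, whose functions $\rho,W,w$ extend those of $L$, such that
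$$
\|L'^{-1}-\cL^{-1}\oplus0\|_w<\eta .
$$
Here the space of $\cL$ is embedded in that of $L'$ by an isometry which is the identity on ${\rm L}_2(0,\ell)$ and respects complex conjugation and the weights.}

\medskip

{\bf Proof.} In the variables $f=y/\rho$, $g=\rho^2f'$ the homogeneous equation reads $f'=\rho^{-2}g$, $g'=\rho^2Wf$. The inverse of a cell has the kernel
$$
\rho(x)\rho(x')f_1(\min\{x,x'\})f_2(\max\{x,x'\})\big/(g_1f_2-f_1g_2),
$$
where the solutions $f_1$ and $f_2$ satisfy the left and the right boundary condition. Consider three kinds of intervals of length $\varsigma\to0$ with constant coefficients, where $\kappa>0$, $\sigma\in\Sigma_0$ and $b\in\Sigma$:
\begin{center}
\begin{tabular}{lllll}
&$\rho^2$&$W$&limit of the transfer map&term in the form\\ \hline
resistor&$\kappa\varsigma$&$b$&$f\mapsto f+g/\kappa$&$\kappa|f_{\rm right}-f_{\rm left}|^2$\\
shunt&$1$&$1+\sigma/\varsigma$&$g\mapsto g+\sigma f$&$\sigma|f|^2$\\
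mass&$1/\varsigma$&$b$&$g\mapsto g+bf$&$b|f|^2$
\end{tabular}
\end{center}
On resistors and shunts $\int\rho^2\to0$. On a mass $\int\rho^2=1$, and the constants on it are identified with one coordinate of $\mathbb C^d$. Join finitely many such intervals and smooth pieces in a row. Between them insert still shorter intervals on which $\rho$ and $W$ are interpolated smoothly, and interpolate $w$ across the intervals of negligible $\int\rho^2$. A free or a Dirichlet right end is the limit $h\to0$ or $h\to\infty$. The transfer matrices converge. The limiting Wronskian is nonzero, because the real part of the limiting form dominates the squared norm. Hence the kernels converge in the Hilbert--Schmidt norm to the inverse of the operator defined by the sum of all the terms, in which the values of $f$ at massless nodes are eliminated. By lemma 1(a) the approximating cells can be taken simple.

The doubling is such a row: the piece $[0,\ell]$, a shunt $h$, a resistor $\beta$, a shunt $h$ and the reflected piece with a Dirichlet end. For the attachment take $k+1$ resistors $\kappa$ separated by $k$ shunts $\kappa\zeta$, $\zeta\in\Sigma_0$. Elimination of the inner nodes leaves a $2\times2$ matrix with off-diagonal entries $-\kappa/u_k(\zeta)$ and diagonal entries $\kappa(1-u_{k-1}(\zeta)/u_k(\zeta))$, where $u_k$ is a monic polynomial of degree $k$. Fix $k>9\pi/\varepsilon$ and a large $|\zeta|$. As $\arg\zeta$ runs through $[\varepsilon/3,2\varepsilon/3]$, the argument of $u_k$ takes all values. So any number $a\ne0$ occurs as the off-diagonal entry, with diagonal entries bounded by $|a|$ times a constant depending only on $\varepsilon$. Use such links for $\beta$ and for the off-diagonal entries of $B$. Subtract their diagonal entries from $h$ and from the diagonal of $B$. For small $c_\varepsilon$ the remainders lie in $\Sigma_0$ and $\Sigma$, so they define a shunt and $d$ masses. The lemma is proved.

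\medskip

As $\eta\to0$, the eigenvalues of $L'$ tend to those of $\cL$ or to infinity, and the Riesz projections converge. From now on operators are extended by zero to larger spaces without comment.

\medskip

{\bf Definition 2.} {\it A connected open set $\Omega\subset\Sigma$ is} admissible {\it if it contains all points of $\Sigma$ of large modulus. For a polynomial $p$ put $|p|_\Omega=\sup_{z\in\Omega}|p(1/z)|$.}

\medskip

{\bf Lemma 3.} {\it Let the spectrum of a simple cell $L$ lie in an admissible set $\Omega$. Let $f_1,\dots,f_r$ be finitely supported functions on the spectrum with $|f_i|<\gamma_i$. Then there are polynomials $p_i$ with $p_i(L^{-1})$ arbitrarily close to $f_i(L)$, and an admissible set $\Omega'\subset\Omega$ containing the spectrum, such that $|p_i|_{\Omega'}<\gamma_i$.}

\medskip

{\bf Proof.} Take a large circle $|z|=T$ which passes through no eigenvalue and encloses the supports. The set $\Omega\cap\{|z|<T\}$ is connected. Draw in it a simple polygonal arc through all the enclosed eigenvalues, ending on the circle. The map $z\mapsto1/z$ sends the union of the arc and $\{|z|\geqslant T\}\cup\{\infty\}$ onto a disc with an arc attached. Extend $f_i$ to a continuous function on this compact set, equal to zero on the disc and of modulus less than $\gamma_i$. By Mergelyan's theorem [14, ch.\,20] it is a uniform limit of polynomials $p$. Then $p(L^{-1})\to f_i(L)$. Indeed, only finitely many simple eigenvalues lie on the arc, and the rest contribute a Cauchy integral over the boundary of the disc. Choose $p_i$ and $\gamma_i'<\gamma_i$ with $|p_i|<\gamma_i'$ on the compact set. For $\Omega'$ take the component of $\{z\in\Omega:|p_i(1/z)|<\gamma_i'\ \mbox{for all}\ i\}$ which contains the arc.

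\sect{\S\,4. Nilpotent Jacobi matrices}

In this section $K\to\infty$ through even integers and $t=n/K$. Define monic polynomials by $\pi_{-1}=0$, $\pi_0=1$ and
$$
\pi_{n+1}=(z-b_n)\pi_n-a_n\pi_{n-1},\qquad b_n=\frac{2n+1}K-1,\quad a_n=-t(1-t),\quad 0\leqslant n<K .
$$
The corresponding Jacobi matrix has norm at most $2$; it represents a nilpotent element of $\mathfrak{sl}_2$. Let $\Lambda_0(f)$ be the upper left entry of the polynomial $f$ of this matrix. The $\pi_n$ are orthogonal with respect to $\Lambda_0$, and $\Lambda_0(\pi_n^2)=d_n:=a_1\cdots a_n$. Note that $|d_n|\geqslant e^{-2K}$ for $n<K$.

\medskip

{\bf Lemma 4.} {\it One has $\pi_K=z^K$. For $n<K$ put $Q_n=\pi_n/\pi_n(0)$. Then $\pi_n^2/d_n=(-1)^n\binom{K-1}nQ_n^2$. On a fixed disc about $z=0$, uniformly in $n\leqslant K-2$,
$$
Q_{n+1}/Q_n=\omega(z,t)+o(1),\qquad \pi_{n+1}/\pi_n=(1-t)\,\omega(z,t)+o(1),
$$
where $\omega=1+z+O(z^2)$ is analytic in $z$ and continuous in $t\in[0,1]$.}

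\medskip

{\bf Proof.} Integration by parts shows that the polynomials
$$
Q_n(z)=\frac{K^K}{(K-1)!}\int_0^\infty(1+z/s)^n\,s^{K-1}e^{-Ks}\,ds
$$
satisfy $(K-1-n)Q_{n+1}=(Kz+K-1-2n)Q_n+nQ_{n-1}$ for $n\leqslant K-2$. For $n=K-1$ the left side is replaced by the boundary term $(Kz)^K/(K-1)!$. Hence $\pi_n=Q_n\prod_{k=1}^n(1-k/K)$, and the identities follow. For small $z$ the part of the integral outside a fixed neighbourhood of $s=1$ is exponentially small. Inside it the phase $\ln s-s+t\ln(1+z/s)$ has one critical point $s(z,t)=1+O(z)$, which is nondegenerate uniformly in $t$. The saddle point method gives the ratio asymptotics with $\omega=1+z/s(z,t)$.

\medskip

We shall twice use the following remark. If $A$ is a symmetric matrix and the Hilbert--Schmidt norm $\|A-I\|_2$ is small, then
\begin{equation}
A=\Theta\Theta^T,\qquad\Theta\ \mbox{lower triangular},\qquad\|\Theta-I\|_2\leqslant2\|A-I\|_2 .
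\label{chol}
\end{equation}
This follows from the contraction principle applied to $X+X^T+XX^T=A-I$.

\medskip

{\bf Statement 1.} {\it There are absolute constants $C_0\geqslant1$ and $0<c_+<c_-/20$ for which the following holds. Put $\mathbb D_\pm=\{|z+c_\pm|<c_\pm/10\}$ and $\tau=e^{-c_+K/2}$. Let $(\nu_1^*,\dots,\nu_N^*)$ belong to a certain dense set of tuples of distinct points of $\mathbb D_+\cup\mathbb D_-$, let $P(z)=\prod(z-\nu_i^*)$, and let $\alpha_i^*\ne0$. Then for large $K$ there are points $\nu_i^K=\nu_i^*+O(1/K)$ such that to all parameters with
\begin{equation}
|\nu_i-\nu_i^K|\leqslant K^{-2},\qquad|\alpha_i/\alpha_i^*-1|\leqslant1/10
\label{box}
\end{equation}
there corresponds a $K\times K$ matrix
$$
J=\begin{pmatrix}{\rm diag}(\tilde\nu_i)&{\bf r}&0\\ {\bf r}^T&\tilde b&{\bf a}^T\\0&{\bf a}&B'\end{pmatrix},\qquad\|J\|\leqslant C_0,
$$
similar to a single nilpotent Jordan block. Here $B'$ is a Jacobi matrix, $\bf a$ is a nonzero multiple of the first coordinate vector, ${\bf r}=(r_1,\dots,r_N)^T$, and
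$$
\tilde\nu_i=\nu_i+O(\tau^2),\qquad r_i^2=\frac{\tau^2}{\alpha_i}\Big(\frac{P(-1)^2}{P'(\nu_i^*)^2}+o(1)\Big).
$$
The diagonal entries and the squares of the other entries are continuous in the parameters. Moreover, for some $m=m(K)$:

{\rm(a)} if $\nu_i\in\mathbb D_-$, the $i$-th coordinate vector is at distance $O(\tau)$ from $\ran J^m$;

{\rm(b)} if $\xi\in\ran J^m$ and $\xi''$ consists of its last $K/2$ coordinates, then
$$
\Big(\sum_{\nu_i\in\mathbb D_+}|\xi_i|^2\Big)^{1/2}\leqslant C_0\|\xi''\|+o(1)\|\xi\| .
$$
The symbols $O$ and $o$ may depend on $N,\nu^*,\alpha^*$, and are uniform in {\rm(\ref{box})}.}

\medskip

{\bf Proof.} The constant $c_-$ is taken sufficiently small, and $c_+$ is chosen after it. Consider the functional
$$
\Lambda(f)=\sum_{i=1}^N\alpha_if(\nu_i)+\tau^2\Lambda_0(f),\qquad\nu_i=\nu_i^*+O(1/K).
$$
Its monic orthogonal polynomials and the related quantities are marked with a tilde.

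{\it Step 1. Hankel determinants.} Let $D_n$ denote the Hankel determinant of order $n$, and let $s_n$ be the sum of the zeros of $\pi_n$. For $S\subset\{1,\dots,N\}$ put $k=|S|$ and $P_S=\prod_{i\in S}(z-\nu_i)$. Heine's formulas (see [15, \S\,2.2]) give
$$
\Delta_n:=\frac{D_n[\tau^{-2}\Lambda]}{D_n[\Lambda_0]}=\sum_ST_{n,S},\qquad
\Delta_n\tilde\pi_n=\sum_ST_{n,S}\,P_S\,\pi^S_{n-k},
$$
$$
T_{n,S}=\prod_{i\in S}\frac{\alpha_i}{\tau^2}\prod_{i<j\in S}(\nu_i-\nu_j)^2\ \frac{D_{n-k}[P_S^2\Lambda_0]}{D_n[\Lambda_0]},
$$
where the $\pi^S_j$ are the monic orthogonal polynomials of $f\mapsto\Lambda_0(P_S^2f)$. Let $x_1,\dots,x_{2k}$ be the zeros of $P_S^2$. By Christoffel's formula (see [15, \S\,2.5]), $D_j[P_S^2\Lambda_0]/D_j[\Lambda_0]$ equals $\det\big(\pi_{j+i-1}(x_l)\big)_{i,l=1}^{2k}$ divided by the Vandermonde determinant of the $x_l$. Likewise $P_S^2\pi_j^S$ is the monic combination of $\pi_j,\dots,\pi_{j+2k}$ which vanishes at the $x_l$. These expressions are analytic in the $x_l$, so lemma 4 applies to them at coinciding points as well. In the limit the determinant becomes a Vandermonde determinant in the values of the univalent function $(1-t)\omega(\cdot,t)$.

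Fix $t^*<1$ and put $\zeta_i=(1-t)\omega(\nu_i^*,t)$. Uniformly for $N\leqslant n\leqslant t^*K$ we obtain
\begin{equation}
T_{n,S}=\frac{C_S(t)+o(1)}{d_{n-k}\cdots d_{n-1}}\,\prod_{i\in S}\frac{\alpha_i}{\tau^2}\,\pi_{n-k}(\nu_i)^2
\label{T}
\end{equation}
with continuous nonvanishing $C_S$. The sum of the zeros of $P_S^2\pi^S_{n-k}$ is $s_{n+k}+2\sum_S\zeta_i+o(1)$. So the sum of the zeros of $P_S\pi^S_{n-k}$ equals
\begin{equation}
s_n+\sum_{i\in S}(2t-1+2\zeta_i-\nu_i)+o(1).
\label{zeros}
\end{equation}

{\it Step 2. Choice of the points.} By lemma 4, $\tau^{-2}|\pi_n(\nu_i)^2/d_n|=\exp(K\Psi_i(t)+o(K))$, where
$$
\Psi_i(t)=c_+-t\ln t-(1-t)\ln(1-t)+2\int_0^t\ln|\omega(\nu_i^*,s)|\,ds .
$$
Therefore $|T_{n,S}|=\exp(K\sum_S\Psi_i(t)+o(K))$. Since $c_-$ is small, $\Psi_i>0$ on $[0,0.999]$ and $\Psi_i(1)<0$. Also $\Psi_i'=\ln|\chi_i|$, where $\chi_i=-(1-t)\,\omega(\nu_i^*,t)^2/t$, and $|\chi_i|<1/200$ on $[0.999,1]$. Thus $\Psi_i$ has a single zero $t_i\in(0.999,1)$, which increases strictly with ${\rm Re}\,\nu_i^*$. The dense set in the statement is the set of tuples for which the $t_i$ are distinct.

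Take $t^*>\max t_i$, and surround the $t_i$ by disjoint closed intervals $I_i\subset(0.999,t^*)$. Outside these intervals one term $T_{n,S}$ exceeds all the others by an exponential factor. For $t\in I_i$ two terms dominate, those of $S=\{j:t_j>t_i\}$ and of $S\cup\{i\}$. By (\ref{T}) their ratio satisfies
$$
X_n:=\frac{T_{n,S\cup\{i\}}}{T_{n,S}}=(\Gamma_i(t)+o(1))\,\frac{\alpha_i\,\pi_n(\nu_i)^2}{\tau^2d_n},\qquad\frac{X_{n+1}}{X_n}=\chi_i+o(1),
$$
with continuous nonvanishing $\Gamma_i$. We must prevent cancellation of these two terms. For the parameters $\nu^*,\alpha^*$ let $n_i$ be the first index with $t\in I_i$ and $|X_n|\leqslant1$; then $\ln|X_{n_i}|$ is bounded. Replacing $\nu_i^*$ by $\nu_i^*+s/K$, with $s$ real and bounded, adds
$$
2s\int_0^t{\rm Re}\,\partial_z\ln\omega(\nu_i^*,t')\,dt'+o(1)
$$
to $\ln|X_n|$, and the integral is close to $1$. Such shifts of the other points add $o(1)$. So we can choose $\nu_i^K$ with $|X_{n_i}|=1/10+o(1)$ for every $i$. Then, for all parameters in (\ref{box}) and all $t\in I_i$,
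\begin{equation}
|X_n|\leqslant1/5\quad\mbox{or}\quad|X_n|\geqslant5 .
\label{nonres}
\end{equation}

{\it Step 3. Bounds for the coefficients.} By (\ref{nonres}), $|\Delta_n|$ is comparable with the largest $|T_{n,S}|$. We have $\tilde d_n=\tau^2d_n\Delta_{n+1}/\Delta_n$ and $\tilde b_n=\tilde s_{n+1}-\tilde s_n$ for $n\geqslant N$, and $\tilde a_n=\tilde d_n/\tilde d_{n-1}$ for $n>N$. Formula (\ref{T}) gives
$$
d_nT_{n+1,S}/T_{n,S}=(1+o(1))\,d_{n-k}\prod_{i\in S}\zeta_i^2 .
$$
In particular $\tilde d_N=\tau^2(P(-1)^2+o(1))$, and $\tilde a_n=a_{n-k}(1+o(1))$ wherever one term dominates. For $t\in I_i$ there is an extra factor $(1+X_{n+1})(1+X_{n-1})/(1+X_n)^2$. By (\ref{nonres}) its modulus is at most $3/|\chi_i|$, while $|a_n/\chi_i|\leqslant2$.

Next put $Y_{i,n}=\alpha_i\,\partial\ln\Delta_n/\partial\alpha_i=\sum_{S\ni i}T_{n,S}/\Delta_n$. Up to exponentially small errors, $Y_{i,n}$ equals $1$ to the left of $I_i$, equals $X_n/(1+X_n)$ on $I_i$, and equals $0$ to the right of $I_i$. By (\ref{zeros}),
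$$
\tilde b_n=b_n+\sum_i(Y_{i,n+1}-Y_{i,n})(2t-1+2\zeta_i-\nu_i)+o(1).
$$
For each $n$ all but at most one of the terms in this sum are negligible.

It remains to consider $t^*K-2\leqslant n\leqslant K$. Let ${\cal K}_n(x,y)=\sum_{j<n}\pi_j(x)\pi_j(y)/d_j$. Then
$$
\Delta_n=\det\big(\delta_{ij}+\tau^{-2}\alpha_i{\cal K}_n(\nu_i,\nu_j)\big),\qquad
\tilde\pi_n=\pi_n-\tau^{-2}\sum_i\alpha_i\tilde\pi_n(\nu_i)\,{\cal K}_n(\cdot,\nu_i).
$$
Here all $\Psi_i$ are negative. Hence $\tau^{-1}|d_{n-1}|^{-1/2}(|\pi_n|+|\pi_{n-1}|)$ is exponentially small within distance $1/K$ of each $\nu_i$; for $n=K$ use $\pi_K=z^K$. By the Christoffel--Darboux formula and Cauchy's estimate, $\tau^{-2}{\cal K}_n(\nu_i,\nu_j)$ is exponentially small. So are $\Delta_n-1$, $\tilde s_n-s_n$ and $Y_{i,n}$.

Thus for large $K$ all $\tilde a_n$ and $\tilde b_n$ are bounded by an absolute constant, which does not depend on $c_\pm$. For $t\leqslant1/2$ they differ from $a_n$ and $b_n$ by $o(1)$. Also $|\tilde d_n|\geqslant e^{-4K}$, since $|\Delta_{n+1}/\Delta_n|=e^{o(K)}$.

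{\it Step 4. The matrix $J$.} The zeros of $\tilde\pi_N$ are $\tilde\nu_i=\nu_i+O(\tau^2)$. Normalize the polynomials $\tilde\pi_N/(z-\tilde\nu_i)$, $1\leqslant i\leqslant N$, and $\tilde\pi_n$, $N\leqslant n<K$, with respect to $\Lambda$. They form a basis $q_1,\dots,q_K$ with $\Lambda(q_jq_l)=\delta_{jl}$. The matrix $\tilde J=(\Lambda(zq_jq_l))$ has the required shape, with $r_i^2=\tilde d_N/(\alpha_iP'(\nu_i^*)^2+o(1))$, and its norm is bounded by an absolute constant. By the recurrence relation the sum of the moduli of the coefficients of each $q_j$ is at most $C_1^K$, where $C_1$ is absolute.

Define $\Lambda'(f)=\Lambda(f\bmod z^K)$. Since $\Lambda_0$ vanishes on multiples of $z^K$, we have $(\Lambda-\Lambda')(z^j)=O((2c_-)^K)$ for all $j$. Choose $c_-$ with $2c_-C_1^2<e^{-2}$. Then the matrices $(\Lambda'(q_jq_l))$ and $(\Lambda'(zq_jq_l))$ differ from $I$ and $\tilde J$ by $O(e^{-K})$ in the Hilbert--Schmidt norm. Orthonormalize the basis with respect to $\Lambda'$ by means of (\ref{chol}), keeping the notation $q_j$. This preserves the degrees and does not change $q_1,\dots,q_{N+1}$. Let $J$ be the matrix, in this basis, of multiplication by $z$ in $\mathbb C[z]/(z^K)$. It is similar to a nilpotent Jordan block. It has the same shape and the same $\tilde\nu_i,r_i$ as $\tilde J$, and $J-\tilde J=O(e^{-K})$.

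{\it Step 5. Property {\rm(a)}.} By Runge's theorem fix a polynomial $g_0$ with $g_0(0)=0$ such that $|g_0-1|\leqslant1/10$ for $|z+c_-|\leqslant c_-/5$, and $|g_0|\leqslant1/10$ for $|z|\leqslant c_-/5$ and for $|z+1|\leqslant1/2$. Put $m=\lfloor K/(400\deg g_0)\rfloor$ and
$$
g=\sum_{j=m}^{2m-1}\binom{2m-1}j\,g_0^j(1-g_0)^{2m-1-j}.
$$
Then $z^m$ divides $g$ and $\deg g\leqslant K/200$. On the first disc $|g-1|\leqslant2^{-m}$, and on the other two $|g|\leqslant2^{-m}$. For small $c_+$ we have $2^{-m}\leqslant\tau$. When $g(J)$ is applied to the $i$-th coordinate vector, $i\leqslant N$, one may replace $J$ by its leading block of size $\lfloor K/100\rfloor$. By step 3 this block is, up to $O(\tau)$, the direct sum of ${\rm diag}(\tilde\nu_i)$ and a matrix within $1/4$ of $-I$. The Cauchy integral over the three circles now shows that $g(J)$ fixes this vector up to $O(\tau)$ if $\nu_i\in\mathbb D_-$.

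{\it Step 6. Property {\rm(b)}.} If $\xi\in\ran J^m$, then $\sum\xi_jq_j$ is divisible by $z^m$. So its values on $\mathbb D_+$ are $O(KC_1^K(2c_+)^m)\|\xi\|$, which is $o(1)\|\xi\|$ for small $c_+$. For $j\leqslant N$ we have $\sqrt{\alpha_i}\,q_j(\nu_i)=\pm\delta_{ij}+o(1)$. Hence for $\nu_i\in\mathbb D_+$
$$
\pm\xi_i=[\xi,{\bf t}_i]+o(1)\|\xi\|,\qquad{\bf t}_i=\big(\sqrt{\alpha_i}\,q_j(\nu_i)\big)_{j>N}.
$$
Up to $O(e^{-K})$, the squares of the coordinates of ${\bf t}_i$ are
$$
\alpha_i\tilde\pi_n(\nu_i)^2/\tilde d_n=\alpha_i\,\partial\ln\tilde d_n/\partial\alpha_i=Y_{i,n+1}-Y_{i,n}.
$$
By (\ref{nonres}) and the geometric decrease of $X_n$, the sum of their moduli is bounded by an absolute constant. The part of this sum with $t\notin I_i$ tends to zero. As the intervals $I_i$ are disjoint, (b) follows.

\sect{\S\,5. Confluence of eigenvalues}

{\bf Statement 2.} {\it Let the spectrum of a simple cell $L$ lie in an admissible set $\Omega$. Let $\Pi^+$ and $\Pi^-$ be the Riesz projections of two disjoint finite sets of eigenvalues, and let $\eta>0$. By finitely many attachments and applications of lemma 2, together with changes of $W$ on $(0,1)$ which are arbitrarily small in any given ${\rm C}^k$ norm, one can arrive at an attachment $\cL$ in a space ${\rm L}_2(0,\ell)\oplus\cF$ which satisfies the hypothesis of lemma 2 and has the following properties.

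{\rm(i)} The spectrum of $\cL$ lies in $\Omega$, and $\|\cL^{-1}-L^{-1}\oplus Z\|_w<\eta$, where $Z$ is symmetric and $\|p(Z)\|_w\leqslant|p|_\Omega$ for all polynomials $p$.

{\rm(ii)} $\cL$ has an eigenvalue $\lambda$ whose root subspace $E$ has even dimension and carries a single Jordan block. Its Riesz projection $\Pi$ satisfies $\|\Pi-(\Pi^++\Pi^-)\oplus P'\|_w<\eta$ for an orthogonal projection $P'$ in $\cF$.

{\rm(iii)} There is an invariant subspace $U\subset E$ such that every $v\in\ran\Pi^-$ lies within $\eta\|v\|$ of $U$ in the norm $\|\cdot\|_w$. If $\Pi\varphi,\Pi\tilde\varphi\in U$, then
\begin{equation}
|[\Pi^+\varphi,\tilde\varphi]|\leqslant C\,\|\varphi_\cF\|\,\|\tilde\varphi_\cF\|+\eta\,\|\varphi\|\,\|\tilde\varphi\|,\qquad
\|\Pi^+\varphi\|\leqslant\eta\,\|\varphi\|_w ,
\label{U}
\end{equation}
where $\varphi_\cF$ is the component in $\cF$ and $C$ is an absolute constant.}

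\medskip

{\bf Proof.} {\it Step 1. A local case.} Fix $C_\varepsilon\geqslant10C_0$ with $C_\varepsilon\geqslant2C_0/c_\varepsilon$. Suppose first that for some $\lambda$ and complex $R\ne0$ the disc $|z-\lambda|\leqslant C_\varepsilon|R|$ lies in $\Omega$, that the two given sets lie in $\lambda+R\,\mathbb D_+$ and $\lambda+R\,\mathbb D_-$, and that the disc contains no other eigenvalues. The first set may be empty. In this case one attachment will suffice. We use the variable $(z-\lambda)/R$ and keep the notation for the rescaled operators.

By lemma 1(c) we may assume that the $N$ eigenvalues $\nu_i^*$ in the disc belong to the dense set of statement 1. Let $e_i$ be the eigenfunctions with $[e_i,e_i]=1$; then $\delta(e_i)\ne0$. Put $\alpha_i^*=P(-1)^2/(P'(\nu_i^*)\delta(e_i))^2$. By a further change of $W$ of size $O(1/K)$ move the eigenvalues to $\nu_i^K$. For the changed cell write
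$$
\mu(z):=[(z-L)^{-1}\delta,\delta]=\sum_i\frac{\delta(e_i)^2}{z-\nu_i^K}+\mu_0(z).
$$
The function $\mu_0$ is analytic for $|z|\leqslant10C_0$ and bounded there uniformly in $K$. It accounts for the infinitely many other eigenvalues, and it has to be compensated exactly.

Take $J$ from statement 1, and let $\bf e$ be the coordinate vector corresponding to the entry $\tilde b$. Then $[(z-J)^{-1}{\bf e},{\bf e}]=1/F(z)$, where
$$
F(z)=z-\tilde b-\sum_i\frac{r_i^2}{z-\tilde\nu_i}-[(z-B')^{-1}{\bf a},{\bf a}].
$$
Subscripts $+$ and $-$ will denote the regular and the principal part of a Laurent series in $2C_0\leqslant|z|\leqslant10C_0$. Put $u=1-\tau^2(\mu_0/F)_+$. Then $u=1+O(\tau^2)$ for $|z|\leqslant3C_0$. From $uF=F-\tau^2\mu_0+\tau^2F\,(\mu_0/F)_-$ we get $(uF)_+=z-b-\tau^2\mu_0$ with $b=\tilde b+O(\tau^2)$. Therefore
\begin{equation}
uF=z-b-\tau^2\mu_0-\sum_i\frac{u(\tilde\nu_i)r_i^2}{z-\tilde\nu_i}-[(z-B')^{-1}u(B'){\bf a},{\bf a}].
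\label{uF}
\end{equation}
For large $K$ the continuous map
$$
\nu_i\mapsto\nu_i^K+\nu_i-\tilde\nu_i,\qquad\alpha_i\mapsto\frac{\alpha_i\,u(\tilde\nu_i)\,r_i^2}{\tau^2\delta(e_i)^2}=\alpha_i^*+o(1)
$$
sends the polydisc (\ref{box}) into itself. Choose the parameters at a fixed point, which exists by Brouwer's theorem. Then $\tilde\nu_i=\nu_i^K$ and $u(\tilde\nu_i)r_i^2=\tau^2\delta(e_i)^2$.

Since $\|u(B')-I\|_2=O(\tau^2\sqrt K)$, we can write $u(B')=\Theta\Theta^T$ as in (\ref{chol}). The matrix $B''=\Theta^TB'(\Theta^T)^{-1}=\Theta^{-1}B'\Theta$ is symmetric and upper Hessenberg with nonzero subdiagonal, so it is a Jacobi matrix. The vector ${\bf a}''=\Theta^T{\bf a}$ is a multiple of $\bf a$. Let $\cL$ be the attachment of
$$
B=\begin{pmatrix}b&{\bf a}''^{\,T}\\{\bf a}''&B''\end{pmatrix}
$$
with $\beta=\tau$ and weights $w_k=e^{c_+k/4}\leqslant\tau^{-1/2}$. Then $\|B\|\leqslant2C_0$ and $\|B\|_w\leqslant10C_0$. Denote the first coordinate vector of the attached space again by $\bf e$. By (\ref{uF}), $uF=z-b-\tau^2\mu-[(z-B'')^{-1}{\bf a}'',{\bf a}'']$. Hence
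\begin{equation}
(z-\cL)^{-1}{\bf e}=\frac{\Phi(z)}{u(z)F(z)},\qquad\Phi(z)=\big(\tau(z-L)^{-1}\delta,\ 1,\ (z-B'')^{-1}{\bf a}''\big).
\label{res}
\end{equation}
On compact subsets of $\{|z|\geqslant3C_0\}$ free of eigenvalues of $L$, the resolvents of $\cL$ and $L\oplus B$ differ by $O(\tau)$, and so by $O(\tau^{1/2})$ in the weighted norm. Together with von Neumann's inequality for $B$ in the weighted norm, this gives (i), where $Z$ is the inverse of the attached matrix in the original scale. It also shows that the Riesz projection $\Pi$ of $\cL$ for $|z|<3C_0$ is $O(\tau)$-close to $(\Pi^++\Pi^-)\oplus I$, and thus has rank $K$.

{\it Step 2. Comparison with $J$.} Since $\tilde\nu_i\ne0$, the eigenvector of $J$ has a nonzero component along $\bf e$. As $J$ is symmetric, $\bf e$ is cyclic. For a polynomial $g$ put $\xi=g(J){\bf e}$, and write $\xi=(\xi_1,\dots,\xi_N,\xi')$. We claim that, with suitable signs of the $e_i$,
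\begin{equation}
g(\cL)\Pi{\bf e}=\Big(\sum_i\xi_ie_i,\ \xi'\Big)+O(\tau)\|\xi\|
\label{int}
\end{equation}
uniformly in $g$. Let $f=g/F$. Then $f_-(z)=[(z-J)^{-1}\xi,{\bf e}]$, so $f_-=O(\|\xi\|)$ on the circle $|z|=3C_0$. The Cauchy formula for $g(J){\bf e}$ shows that the components of $\xi$ are $f_+(\tilde\nu_i)r_i$, $\frac1{2\pi i}\oint f_-$ and $f_+(B'){\bf a}$. By (\ref{res}), the left side of (\ref{int}) equals $\frac1{2\pi i}\oint(f_++f_-)\,u^{-1}\Phi\,dz$. The contribution of $f_+$ is exactly
$$
\Big(\sum_iu(\tilde\nu_i)^{-1/2}\xi_ie_i,\ 0,\ \Theta^{-1}f_+(B'){\bf a}\Big).
$$
The contribution of $f_-$ is $\big(0,\frac1{2\pi i}\oint f_-,0\big)+O(\tau)\|\xi\|$, because $\oint f_-(z)(z-B'')^{-1}dz=0$. This proves (\ref{int}).

Thus $g(J){\bf e}\mapsto g(\cL)\Pi{\bf e}$ is a well-defined injective map of $\mathbb C^K$ into $E=\ran\Pi$, and it intertwines $J$ and $\cL$. It is onto since $\dim E=K$. This gives (ii). Let $U$ be the image of $\ran J^m$. Property (a), formula (\ref{int}) and the bound $w_k\leqslant\tau^{-1/2}$ give the first assertion of (iii). If $\Pi\varphi\in U$, property (b) gives
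$$
\Big(\sum_{\nu_i\in\mathbb D_+}|[\varphi,e_i]|^2\Big)^{1/2}\leqslant C_0\|\varphi''\|+o(1)\|\varphi\|,
$$
where $\varphi''$ consists of the last $K/2$ coordinates. Now $\Pi^+\varphi=\sum[\varphi,e_i]e_i$, with the sum over the same indices. Also $\|\varphi''\|\leqslant\|\varphi_\cF\|$ and $\|\varphi''\|=o(1)\|\varphi\|_w$. This yields (\ref{U}). The small changes of $W$ affect $L^{-1}$ and $\Pi^\pm$ as little as we please, so the local case is settled.

{\it Step 3. The general case.} Choose $\lambda\in\Omega$ outside the spectrum, and $R$ so small that the disc of step 1 lies in $\Omega$ and contains no eigenvalues. Assign distinct destinations in $\lambda+R\,\mathbb D_\pm$ to the eigenvalues of the two sets. We move the eigenvalues there one after another. Each travels along a polygonal path in $\Omega$ which avoids the other eigenvalues and destinations.

Divide the path into short segments. For a segment from $\lambda'$ to $\lambda''$ apply the local case with centre $\lambda''$, scale $(\lambda''-\lambda')/c_-$ and empty first set, and then apply lemma 2. This replaces a cluster of eigenvalues near $\lambda'$ by a larger cluster arbitrarily near $\lambda''$. The permitted length of a segment depends only on the distance from the path to $\partial\Omega$ and to the other eigenvalues and destinations. It does not depend on the size of the cluster, because the constants of statement 1 are absolute. So the number of steps is fixed in advance. At each step the other eigenvalues move arbitrarily little, and all new eigenvalues outside the cluster are arbitrarily large.

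We obtain a simple cell to which the local case applies with $\lambda$ and $R$. Its inverse is as close as we wish to $L^{-1}\oplus Z_1$ with $Z_1$ as in (i). Its Riesz projections for $\lambda+R\,\mathbb D_\pm$ are as close as we wish to $\Pi^\pm\oplus P^\pm$, where $P^\pm$ are the orthogonal projections onto the coordinates attached while moving the respective set. One more application of the local case finishes the proof. The term $[P^+\varphi,\tilde\varphi]$ only adds $1$ to the constant $C$.

\sect{\S\,6. Construction of the potential}

We construct simple cells $L_n$ in spaces $\cH_n={\rm L}_2(0,\ell_n)$ and put $G_n=L_n^{-1}$. The space $\cH_{n+1}$ will be the orthogonal sum of $\cH_n$, its mirror copy and a remainder. If $\varphi_1,\varphi_2\in\cH_n$ are the first two components of $\varphi\in\cH_{n+1}$, put $\cS^\pm\varphi=\varphi_1\pm\varphi_2$. For $v\in\cH_n$ put $v^\pm=(v/2,\pm v/2,0)$. For operators $A_\pm$ in $\cH_n$ define $A_+\boxplus A_-$ in $\cH_{n+1}$ by
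$$
[(A_+\boxplus A_-)\varphi,\psi]=\tfrac12[A_+\cS^+\varphi,\cS^+\psi]+\tfrac12[A_-\cS^-\varphi,\cS^-\psi].
$$
This operator acts as $A_+$ on even functions and as $A_-$ on odd ones. Its weighted norm is $\max\|A_\pm\|_w$, and $A\boxplus A=A\oplus A\oplus0$.

Along with the cells we construct admissible sets $\Omega_n$ and, for $n\geqslant1$, numbers $\gamma_n>0$ and finite families $\cC_n\ni0$ of symmetric operators in $\cH_n$ with $\|A\|_w\leqslant1$. Put $\cC_{k,k}=\cC_k$ and $\cC_{k,n+1}=\{A_+\boxplus A_-:A_\pm\in\cC_{k,n}\}$. The induction hypothesis is that $\|G_n\|_w<2$, that the spectrum of $L_n$ lies in $\Omega_n$, and that to every $A\in\cC_{k,n}$, $1\leqslant k\leqslant n$, there is assigned a polynomial $p_A$ with
\begin{equation}
\|p_A(G_n)-A\|_w<\gamma_k,\qquad|p_A|_{\Omega_n}<\gamma_k .
\label{hyp}
\end{equation}
We shall always take $p_{A\boxplus A}=p_A$. Start with any simple cell on $[0,1]$ with $w=1$, and with $\Omega_0=\Sigma$. Put $\eta_n=100^{-n}$. The passage from $n$ to $n+1$ has three parts.

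{\it Doubling.} The inverse of the doubling of $L_n$ is $G_n\boxplus G_n^\beta$, where $G_n^\beta$ corresponds to the boundary parameter $h+2\beta$. Choose a small $\beta$ for which this second cell is simple. The two cells have no common eigenvalues, so the doubling has simple spectrum. For small $\beta$ this spectrum lies in $\Omega_n$, and
$$
\|p_{A_+}(G_n)\boxplus p_{A_-}(G_n^\beta)-A_+\boxplus A_-\|_w<\gamma_k,\qquad A_\pm\in\cC_{k,n}.
$$
We may assume throughout that $p_A(0)=0$, since the polynomials in the proof of lemma 3 tend to zero at the origin. Then the operators $p_A(G_n)$ and $p_A(G_n^\beta)$ are compact. By lemma 1(b) the last inequality persists when they are cut off to finitely many eigenvalues. So $A_+\boxplus A_-$ is within $\gamma_k$ of a finitely supported function of the doubling, of modulus less than $\gamma_k$. The same is true for a close enough simple cell $L'$ given by lemma 2. Now lemma 3 supplies polynomials for the pairs with $A_+\ne A_-$, and an admissible set $\Omega'\subset\Omega_n$, such that (\ref{hyp}) holds for $L'$ and all $\cC_{k,n+1}$, $k\leqslant n$.

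Let ${\cal D}_n\subset\cH_n$ be spanned by the step functions with mesh $2^{-n}$ and nodes in $2^{-n}\mathbb Z$ and, if $n\geqslant1$, by the finite-dimensional subspace $M_n$ defined below. Take long initial parts of the even and of the odd spectrum of the doubling. By lemma 1(b), if $L'$ is close enough, the corresponding Riesz projections $\Pi^\pm_{n+1}$ of $L'$ satisfy
\begin{equation}
\|\Pi^\pm_{n+1}\|\leqslant2,\qquad\|\Pi^+_{n+1}+\Pi^-_{n+1}\|\leqslant2,\qquad\|\Pi_{n+1}^\pm v-v^\pm\|_w\leqslant\eta_n\|v\|,\quad v\in{\cal D}_n .
\label{proj}
\end{equation}

{\it Confluence.} Apply statement 2 to $L'$, $\Omega'$ and these projections, with a small $\eta\leqslant\eta_n$. Denote the resulting objects by $\cL_{n+1}$, $\lambda_{n+1}$, $E_{n+1}$, $\Pi_{n+1}$ and $U_{n+1}$. By (i), and since $|p_A|_{\Omega'}<\gamma_k$, the inequalities (\ref{hyp}) remain valid for $\cL_{n+1}^{-1}$.

The invariant subspaces of the Jordan block in $E_{n+1}$ form a chain. Passing to annihilators within $E_{n+1}$ reverses this chain. Hence its middle element, which we call $M_{n+1}$, is its own annihilator in $E_{n+1}$.

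{\it The new family.} Let ${\cal N}_{n+1}$ be the algebra of the operators $p(\cL_{n+1}^{-1})\Pi_{n+1}$ with $p(1/\lambda_{n+1})=0$. Call a pair $\varphi,\psi\in\cH_{n+1}$ {\it null at stage} $n+1$ if $[A\varphi,\psi]=0$ for all $A\in{\cal N}_{n+1}$. If $U\subset E_{n+1}$ is invariant and $\Pi_{n+1}\varphi\notin U$, then ${\cal N}_{n+1}\varphi\supset U$. So for a null pair and any invariant $U\subset E_{n+1}$,
\begin{equation}
\Pi_{n+1}\varphi\in U\quad\mbox{or}\quad\psi\perp U .
\label{alt}
\end{equation}
The numbers $[A\varphi,\psi]$ depend only on the projections of $\varphi$ and $\psi$ to the finite-dimensional space $E_{n+1}$. By compactness there are $\gamma_{n+1}>0$ and a finite subset $\cC_{n+1}\ni0$ of the weighted unit ball of ${\cal N}_{n+1}$ with the following property.

\smallskip

$(*)$ {\it If $\|\varphi\|_{1/w},\|\psi\|_{1/w}\leqslant3$ and ${\rm Re}\,[A\varphi,\psi]<8\gamma_{n+1}$ for all $A\in\cC_{n+1}$, then $\varphi$ and $\psi$ lie within $\eta_{n+1}$, in the norm $\|\cdot\|_w$, of the members of a pair which is null at stage $n+1$.}

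\smallskip

Let $L_{n+1}$ be a simple cell close to $\cL_{n+1}$, given by lemma 2. Every $A\in\cC_{n+1}$ is then as close as we wish to a function of $L_{n+1}$ which is supported by the eigenvalues near $\lambda_{n+1}$ and takes arbitrarily small values. Lemma 3 supplies the polynomials $p_A$ and the set $\Omega_{n+1}\subset\Omega'$.

All inequalities to be preserved are strict and finite in number, and $\|Z\|_w\leqslant1$ in (i). So the induction hypothesis holds for $n+1$. We can also arrange that
\begin{equation}
\|(G_{n+1}-G_n)|_{\cH_n}\|<\eta_n,\qquad\|G_{n+1}-\cL_{n+1}^{-1}\|<\eta_n
\label{conv}
\end{equation}
in both the plain and the weighted norm, and that $W$ changes on $(0,1)$ by less than $\eta_n$ in ${\rm C}^n$. Since $\ell_{n+1}\geqslant2\ell_n$, in the limit we get smooth functions $\rho>0$, $w\geqslant1$ and $W$ on $[0,\infty)$, with $W(x)\in\overline\Sigma$. Put
$$
V=\rho''/\rho+W .
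$$
Then ${\rm Im}\,V\geqslant0$. From now on $L$ is the operator of \S\,2 with this potential.

\medskip

{\bf Statement 3.} {\it The operator $L$ has a bounded inverse $G$, and its numerical range lies in $\overline\Sigma$. Moreover $G_n\to G$ strongly both in $\cH$ and in $\cH_w$.}

\medskip

{\bf Proof.} By (\ref{conv}) and the uniform bounds, the $G_n$ converge strongly in both spaces to an operator $G$. Passing to the limit in the differential equation on bounded intervals, we get $G\varphi\in D(L)$ and $LG\varphi=\varphi$. Let $Ly=0$, and let $\chi$ be a smooth real function of bounded support. Integration by parts gives
$$
\int\chi'^2|y|^2\,dx={\rm Re}\int\big(\rho^2|(\chi y/\rho)'|^2+W|\chi y|^2\big)\,dx\geqslant\|\chi y\|^2 .
$$
Letting $\chi\to1$ with $\sup|\chi'|\to0$, we find $y=0$. Hence $G=L^{-1}$. Finally, for $\varphi\ne0$ the number $(\varphi,G\varphi)/\|G\varphi\|^2$ is a limit of points of the numerical ranges of the $L_n$.

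\sect{\S\,7. Invariant subspaces of operator $L$}

Let $\varkappa$ be one of the two weights $1$ and $w$. The form $[\cdot,\cdot]$ identifies the dual of $\cH_\varkappa$ with $\cH_{1/\varkappa}$; for $\varkappa=1$ both spaces mean $\cH$. If $\varphi$ lies in a proper invariant subspace of $G$ in $\cH_\varkappa$, then there is a nonzero $\psi\in\cH_{1/\varkappa}$ with
\begin{equation}
[p(G)\varphi,\psi]=0\quad\mbox{for all polynomials}\ p .
\label{null}
\end{equation}
The next lemma is the averaging argument of [8] and [10].

\medskip

{\bf Lemma 5.} {\it If unit vectors $\varphi\in\cH_\varkappa$ and $\psi\in\cH_{1/\varkappa}$ satisfy {\rm(\ref{null})}, then there are pairs $\varphi_k,\psi_k$, null at stage $k$, which converge to $\varphi,\psi$ in these spaces.}

\medskip

{\bf Proof.} Let $P_n$ be the operator of restriction to $(0,\ell_n)$. Fix $k$, and choose $n>k$ with $\|\varphi-P_n\varphi\|_\varkappa\|\psi-P_n\psi\|_{1/\varkappa}\leqslant\gamma_k$. Let $A\in\cC_{k,n}$. At every later stage $j$ the operator $p_A(G_j)$ is within $\gamma_k$ of an orthogonal sum of zero and copies of $A$, one of which acts in $\cH_n$. Letting $j\to\infty$ and using (\ref{null}), we get
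$$
|[AP_n\varphi,P_n\psi]|\leqslant2\gamma_k .
$$
For a sequence of signs $s=(s_{k+1},\dots,s_n)$ put $\varphi_s=\cS^{s_{k+1}}\cdots\cS^{s_n}P_n\varphi\in\cH_k$, and define $\psi_s$ likewise. Let $\mathbb E$ be the average over $s$. As $A$ runs through $\cC_{k,n}$, the number $[AP_n\varphi,P_n\psi]$ runs through all the averages $\mathbb E\,[A_s\varphi_s,\psi_s]$ with arbitrary $A_s\in\cC_k$. Therefore
$$
\mathbb E\,\max_{A\in\cC_k}{\rm Re}\,[A\varphi_s,\psi_s]\leqslant2\gamma_k .
$$
The maximum is nonnegative, so it is less than $8\gamma_k$ for at least three quarters of all $s$. By the parallelogram law, $\mathbb E\,\|\varphi_s-P_k\varphi\|_\varkappa^2\leqslant\|\varphi-P_k\varphi\|_\varkappa^2$. Hence $\|\varphi_s-P_k\varphi\|_\varkappa\leqslant2\|\varphi-P_k\varphi\|_\varkappa$ for at least three quarters of all $s$, and the same holds for $\psi$. Choose $s$ with all three properties and apply $(*)$ to $\varphi_s,\psi_s$.

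\medskip

Let $v$ be a dyadic step function of bounded support. Its mirror copies have constant norms, and their supports move to infinity. So (\ref{proj}) gives, for the pairs of lemma 5,
\begin{equation}
[\varphi_k,\Pi_k^+v]\to\tfrac12[\varphi,v],\qquad[\psi_k,\Pi_k^-v]\to\tfrac12[\psi,v].
\label{half}
\end{equation}
By statement 2(iii) the weighted distance from $\Pi_k^-v$ to $U_k$ tends to zero. Choosing $v$ with $[\psi,v]\ne0$, we see that $\psi_k\perp U_k$ is impossible for large $k$. By (\ref{alt}),
\begin{equation}
\Pi_k\varphi_k\in U_k\quad\mbox{for all large}\ k .
\label{inU}
\end{equation}

{\bf Proof of theorem 2.} The operator $G$ is bounded in $\cH_w$ by statement 3. Suppose that it has a nontrivial invariant subspace there, and apply lemma 5 with $\varkappa=w$. By (\ref{inU}) and the second inequality in (\ref{U}), $\|\Pi_k^+\varphi_k\|\to0$. Then (\ref{half}) gives $[\varphi,v]=0$ for all dyadic step functions $v$. This contradicts $\varphi\ne0$.

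\medskip

{\bf Proof of theorem 1.} In view of statement 3 it remains to describe the invariant subspaces of $G$ in $\cH$.

{\it Uniqueness.} Let $M$ and $\widetilde M$ be nontrivial invariant subspaces, possibly equal. Take unit vectors $\varphi\in M$ and $\tilde\varphi\in\widetilde M$, and the sequences $\varphi_k$, $\tilde\varphi_k$ given by lemma 5 with $\varkappa=1$. Both satisfy (\ref{inU}). The space $\cF$ of stage $k$ consists of functions supported beyond $\ell_{k-1}$, so the components of $\varphi_k$ and $\tilde\varphi_k$ in it tend to zero. By the first inequality in (\ref{U}), $[\Pi_k^+\varphi_k,\tilde\varphi_k]\to0$. On the other hand, (\ref{half}), the bound $\|\Pi_k^+\|\leqslant2$ and the density of step functions show that this limit equals $\frac12[\varphi,\tilde\varphi]$. Thus $\widetilde M\subset M^\perp$.

Since $G$ is symmetric, $M^\perp$ is also a nontrivial invariant subspace. Putting it in place of $M$, we get $\widetilde M\subset M$. The roles of the two subspaces can be interchanged, so $\widetilde M=M$. In particular $M^\perp=M$.

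{\it Existence.} Let $n\geqslant1$, and let $\varphi\in M_{n+1}$ be a unit vector. Then $[p(\cL_{n+1}^{-1})\varphi,\varphi]=0$ for all $p$. Apply (\ref{hyp}), for $\cL_{n+1}^{-1}$, to $A\boxplus0$ and $0\boxplus A$ with $A\in\cC_n$. This gives $|[A\cS^\pm\varphi,\cS^\pm\varphi]|\leqslant2\gamma_n$. By $(*)$, and by (\ref{alt}) with $U=M_n$, each of the vectors $\cS^\pm\varphi$ lies within $\eta_n$ of a vector which annihilates $M_n$. Hence
$$
|[\varphi,v]|=\tfrac12\big|[\cS^+\varphi+\cS^-\varphi,v]\big|\leqslant\eta_n\|v\|,\qquad v\in M_n .
$$
By (\ref{proj}) and statement 2(ii), $\|\Pi_{n+1}\|\leqslant3$ and $\|v-\Pi_{n+1}v\|\leqslant3\eta_n\|v\|$. If $\psi\perp M_{n+1}$, then $\Pi_{n+1}\psi\in M_{n+1}$. Therefore
$$
\dist(\Pi_{n+1}v,M_{n+1})=\sup_{\psi\perp M_{n+1},\ \|\psi\|=1}|[v,\Pi_{n+1}\psi]|\leqslant3\eta_n\|v\| .
$$
So every $v\in M_n$ lies within $6\eta_n\|v\|$ of $M_{n+1}$. Start with a unit vector of $M_1$ and project it orthogonally onto $M_2,M_3,\dots$ in turn. The resulting vectors $v_n\in M_n$ converge to a vector $v\ne0$. We have $[\cL_n^{-j}v_n,v_n]=0$ for all $j\geqslant0$, and $\cL_n^{-1}\to G$ strongly by (\ref{conv}). Hence $[G^jv,v]=0$ for all $j\geqslant0$. The closed span of the vectors $G^jv$ is therefore a nontrivial invariant subspace. The theorem is proved.

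\sect{References}

\begin{enumerate}
\item Naimark M. A. \, Investigation of the spectrum and the expansion in eigenfunctions of a nonselfadjoint differential operator of the second order on a semi-axis // Proc. Moscow Math. Soc., 1954, V.3, P.181-270.
\item Stepin S. A. \, Scattering and bound states for nonselfadjoint Schr\"odinger operator // arXiv:1306.6457, 2013.
\item Pavlov B. S. \, Spectral analysis of a dissipative singular Schr\"odinger operator in terms of a functional model // Contemp. Problems in Math. Fundamental Directions, 1991, V.65, P.95-163.
\item Sz.-Nagy B., Foias C. \, Harmonic analysis of operators on Hilbert space, North-Holland, 1970.
\item Marchenko V. A. \, Expansion in eigenfunctions of nonselfadjoint singular second-order differential operators // Mat. Sbornik, 1960, V.52, No.2, P.739-788.
\item Aronszajn N., Smith K. T. \, Invariant subspaces of completely continuous operators // Ann. Math., 1954, V.60, P.345-350.
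\item Gohberg I. C., Krein M. G. \, Theory and applications of Volterra operators in Hilbert space, AMS, 1970.
\item Claude (Anthropic) \, A counterexample to the invariant subspace problem on $\ell^2$ // Preprint, Hexagon 2612.00240v1, 2026.
\item OpenAI \, Backward intertwiners and a transitive commutant // Preprint, 2026.
\item Badea C. \, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces // arXiv:2612.11974, 2026.
\item Tao T. \, A motivated explanation of the negative solution to the invariant subspace problem // arXiv:2612.21477, 2026.
\item Uvarov V. B. \, The connection between systems of polynomials orthogonal with respect to different distribution functions // USSR Comput. Math. Math. Phys., 1969, V.9, No.6, P.25-36.
\item Marchenko V. A. \, Sturm--Liouville operators and applications, Birkh\"auser, 1986.
\item Rudin W. \, Real and complex analysis, 3rd ed., McGraw-Hill, 1987.
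\item Szeg\H{o} G. \, Orthogonal polynomials, 4th ed., AMS, 1975.
\end{enumerate}

\end{document}
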